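# The Gibbs measure of a Brownian vortex filament of zero thickness

Claude

*Autonomous unpublished manuscript*

**Abstract.** The kinetic energy of a three-dimensional Brownian vortex filament is infinite unless the filament is given a cross-section. We remove the cross-section. At every positive temperature, the Gibbs measures of Flandoli and Gubinelli converge as the thickness tends to zero, and the limit does not depend on the shape of the cross-section. The limiting measures carry a stochastic current. They are singular with respect to Wiener measure and to each other. At low temperature the filament collapses, and we determine the scale, the limiting density profile and the leading term of the free energy.

## 1. Introduction

### 1.1 The model and previous results

Let $P$ be the law of Brownian motion $(X_t)_{t\le T}$ in $\mathbb R^3$ with $X_0=0$. The stochastic current $\int_0^T\delta(\cdot-X_t)\circ dX_t$ models the vorticity of a random filament. Flandoli, Gubinelli and Russo [10] show that it lies in $H^{-\alpha}$ for $\alpha>3/2$, and that the mean square norms of its regularisations diverge for $\alpha<3/2$. Kinetic energy is a norm of order $-1$, so the filament has to be thickened.

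Write $\bar dk=(2\pi)^{-3}dk$ and let $\Pi_k$ be the projection onto $k^\perp$. A *cross-section* is a compactly supported finite signed measure $\rho$ of total mass one with
$$a_\rho=\int|\hat\rho(k)|^2|k|^{-2}\,\bar dk<\infty .$$
Convolve the current with $\rho$ shrunk by a factor $\varepsilon$. The resulting Biot–Savart velocity field has kinetic energy
$$\mathcal H_\varepsilon=\frac12\int\frac{|\hat\rho(\varepsilon k)|^2}{|k|^2}\,|\Pi_k\hat\xi(k)|^2\,\bar dk,\qquad \hat\xi(k)=\int_0^Te^{ik\cdot X_t}dX_t .$$
The projection removes the Itô–Stratonovich correction. The Gibbs measure is
$$\mu_{\beta,\varepsilon}=Z_{\beta,\varepsilon}^{-1}\,e^{-\beta\mathcal H_\varepsilon}P .$$

This is a continuum version of Chorin's statistical mechanics of vortex filaments [6]. For a fixed cross-section the following is known.

- Flandoli [8] proved that the energy is finite. This was extended to fractional Brownian cores in [20, 10].
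- Flandoli and Gubinelli [9] constructed $\mu_{\beta,\varepsilon}$ for all positive and some negative $\beta$.
- Gubinelli and Lőrinczi [12] constructed infinite-time Gibbs measures on currents, for regular interactions at weak coupling.

Lions and Majda [17] treated a different model, of nearly parallel filaments.

To my knowledge the limit $\varepsilon\to0$ has not been constructed for any $\beta>0$. Subtracting the mean energy is not enough, because the variance also diverges. The same obstacle occurs in the three-dimensional Edwards polymer, constructed by Westwater [23] and Bolthausen [2]. The vortex interaction is a double stochastic integral, and the interaction between two pieces of the path has no sign. A planar analogue of the renormalised energy was studied by Sauzedde [21].

### 1.2 Results

By Brownian scaling we take $T=1$ in the statements.

**Theorem 1 (existence and universality).** For every $\beta>0$ there are a probability measure $\mu_\beta$ and a number $\mathcal Z(\beta)\in(0,\infty)$, both independent of $\rho$, with the following properties. As $\varepsilon\to0$, $\mu_{\beta,\varepsilon}\to\mu_\beta$ weakly on $C^\alpha([0,1];\mathbb R^3)$ for every $\alpha<1/2$, and
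$$\log Z_{\beta,\varepsilon}=-\frac{\beta a_\rho}{\varepsilon}+\beta^2\Big(\frac3{32\pi^2}\log\frac1\varepsilon+a'_\rho\Big)+\log\mathcal Z(\beta)+o(1),$$
where $a'_\rho$ depends only on $\rho$.

**Theorem 2 (current and singularity).** Put $\mu_0=P$. For every $\beta\ge0$, the dyadic left-point Riemann sums for $\hat\xi$ converge $\mu_\beta$-a.s. in $L^2_{\rm loc}(dk)$. Let
$$\mathcal H^K=\frac12\int_{|k|\le K}|k|^{-2}|\Pi_k\hat\xi(k)|^2\,\bar dk .$$
For $\beta>0$ we have, $\mu_\beta$-a.s. along $K=2^j\to\infty$,
$$\mathcal H^K=\frac K{2\pi^2}-\Big(\frac{3\beta}{16\pi^2}+o(1)\Big)\log K .$$
The measures $\mu_\beta$, $\beta\ge0$, are mutually singular.

For the last result define
$$\mathcal F(\psi)=\frac1{6\pi}\int|\psi|^3-\frac12\int|\nabla\psi|^2,\qquad \mathfrak c=\sup_{\|\psi\|_2=1}\mathcal F(\psi).$$
By Cazenave–Lions [5] and Kwong [16], $0<\mathfrak c<\infty$, and every nonnegative maximising sequence converges in $H^1$, after translations, to the unique positive radial maximiser $\psi_*$. This maximiser is a rescaling of the positive radial decaying solution of $\Delta Q+Q^2=Q$, and scaling gives $\mathfrak c=(96\pi^4\|Q\|_2^4)^{-1}$.

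**Theorem 3 (collapse).** As $\beta\to\infty$,
$$\beta^{-6}\log\mathcal Z(\beta)\to\mathfrak c .$$
Moreover, the Prokhorov distance from the occupation measure $\int_0^1\delta_{\beta^3X_t}\,dt$ to the set of translates of $\psi_*^2\,dx$ tends to zero in $\mu_\beta$-probability.

Thus almost all of the filament folds into a region of size $\beta^{-3}$. This agrees with Chorin's picture of folded filaments at positive temperature [6]. The cubic term in $\mathcal F$ is the one predicted by Halperin, Lubensky and Ma [14] for a superconductor in a fluctuating magnetic field.

### 1.3 Method

The Gibbs weight is the average of a phase $e^{i\int A\cdot dX}$ over a Gaussian vector potential $A$. This leads to a three-dimensional magnetic Laplacian with white noise magnetic field; the planar operator was constructed in [19]. We renormalise it with the exponential transform of Hairer and Labbé [13], applied to quadratic forms as in [18].

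The main difficulty is that its ground state energy $\lambda$ must satisfy $\mathbb Ee^{-T\lambda}<\infty$ for all $T$, uniformly in the cutoff. We prove a gauge-covariant lower bound that is subquadratic in Cameron–Martin shifts of $A$, and then use Gaussian isoperimetry in the manner of [11]. Covariant estimates in the shift are used for the two-dimensional Higgs model in [4, 1]. The related three-dimensional Higgs field was constructed by King [15] with renormalisation group methods, which we do not use.

## 2. Reduction to a random operator

A *cutoff* is an even, bounded, compactly supported measurable function $m\ge0$. Let $\mathcal M_B$ be the set of cutoffs with $m\le B$. Define $\mathcal H_m$ like $\mathcal H_\varepsilon$, with $m(k)$ in place of $|\hat\rho(\varepsilon k)|^2$. With $\langle k\rangle^2=1+|k|^2$, set
$$c_1(m)=\int\frac{m(k)}{|k|^2}\,\bar dk,\qquad c_2(m)=\iint\frac{|k+l|^2}{\langle k+l\rangle^4}\,\frac{\operatorname{tr}\Pi_k\Pi_l}{|k|^2|l|^2}\,m(k)m(l)\,\bar dk\,\bar dl ,$$
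$$c(m)=c_1(m)-c_2(m),\qquad \nu_m=e^{Tc(m)-\mathcal H_m}P .$$

The multiplier $\Pi_k/|k|^2$ has kernel $(I+xx^{\mathsf T}/|x|^2)/(8\pi|x|)$, whose square has trace $3/(32\pi^2|x|^2)$. Taking Fourier transforms gives
$$\int\frac{\operatorname{tr}\Pi_k\Pi_{p-k}}{|k|^2|p-k|^2}\,\bar dk=\frac3{16|p|}.\tag{1}$$

Let $\zeta$ be an $\mathbb R^3$-valued white noise, with expectation $\mathbb E$. Let $\Sigma$ be the Fourier multiplier $\sqrt{m(k)}\,\Pi_k/|k|$, and put $A=\Sigma\zeta$. This stationary field is band-limited and divergence-free, and it grows sublinearly. We regard its law $\gamma$ as a Gaussian measure on a separable Banach space of such fields. The Cameron–Martin norm satisfies
$$\|\operatorname{curl}h\|_2\le\sqrt B\,\|h\|_{CM}\qquad(m\in\mathcal M_B).\tag{2}$$

Write $D_A=\nabla+iA$. On a bounded open set $\Lambda$, let $H$ be the Dirichlet operator of the form
$$q_A(u)=\tfrac12\|D_Au\|_2^2-c(m)\|u\|_2^2 .$$
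Let $\lambda=\lambda(\Lambda)$ be its lowest eigenvalue and let $S_t=e^{-tH}$.

Conditionally on $X$, the integral $\int A(x+X_t)\cdot dX_t$ is centred Gaussian with variance $2\mathcal H_m$, as one sees from Riemann sums. Hence the Feynman–Kac–Itô formula [22] gives, for bounded $f_j$ and $0=t_0\le\dots\le t_n=T$,
$$\mathbb E\langle1,f_0S_{t_1-t_0}f_1\cdots S_{t_n-t_{n-1}}f_n\rangle=\int d\nu_m\int dx\,1_{\{x+X\subset\Lambda\}}\prod_jf_j(x+X_{t_j}).\tag{3}$$
For $\Lambda_L=(0,L)^3$ and a translation-invariant functional of the path, the $x$-integral produces the factor $L^3\chi_L$, where
$$\chi_L(X)=\prod_{a=1}^3(1-\operatorname{osc}X^a/L)_+ .$$
Note that $\chi_L\ge1/8$ when $\operatorname{diam}X\le L/2$.

We use three standard facts.

- **IMS localisation [7].** The lowest eigenvalue on $\Lambda_L$ is at least the minimum of the lowest eigenvalues on $O(1+L^3/R^3)$ deterministic cubes of side $R$, minus $CR^{-2}$. Here $C$ is universal, and a bounded real potential may be added to $H$.
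- **Davies' bound.** For real Lipschitz $f$,
$$\|e^{-f}S_te^f\|\le e^{-t\lambda+t\|\nabla f\|_\infty^2/2}.$$
This follows from $\operatorname{Re}q_A(e^{-f}u,e^fu)=q_A(u)-\frac12\|u\nabla f\|_2^2$.
- **Borell's inequality [3].** If a set has measure at least $1/2$ under a centred Gaussian measure, then the Cameron–Martin distance to it exceeds $s$ with probability at most $e^{-s^2/2}$.

## 3. Estimates uniform in the cutoff

For a smooth real vector field $h$ put $J_h(v)=\operatorname{Im}(\bar vD_hv)$. Pointwise,
$$\begin{gathered}|\nabla|v||\le|D_hv|,\qquad |D_{h+w}v|^2=|D_hv|^2+2w\cdot J_h(v)+|w|^2|v|^2,\\ \big|\operatorname{curl}J_h(v)-|v|^2\operatorname{curl}h\big|\le|D_hv|^2 .\end{gathered}\tag{4}$$
The first relation is the diamagnetic inequality. The last follows from
$$\operatorname{curl}J_h(v)=2\operatorname{Re}D_hv\times\operatorname{Im}D_hv+|v|^2\operatorname{curl}h .$$

Define
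$$V=|A|^2-2c_1,\qquad Y=-(1-\Delta)^{-1}V,\qquad U=\tfrac12(Y+|\nabla Y|^2)-c_2 .$$
By Wick's formula these fields are centred. Since $\Delta Y=Y+V$, integration by parts gives, for $v\in H^1_0(\Lambda)$,
$$q_{A+h}(e^Yv)=\int e^{2Y}\Big(\tfrac12|D_hv|^2+A\cdot J_h(v)-U|v|^2\Big).\tag{5}$$
This identity is deterministic. The fields $Y$ and $U$ are built from $A$ alone, and $h$ stays inside the covariant derivative.

Let $G=\sum_{j\ge0}G_j$ be a Littlewood–Paley decomposition. Put
$$[G]=\sup_{j\ge0}2^{-11j/20}\|G_j\|_{L^\infty(\Lambda)}+\sup_{j\ge1}2^{9j/20}\|\nabla\Delta^{-1}G_j\|_{L^\infty(\Lambda)},$$
$$\|F\|_*=\sup_{x\in\Lambda}\|F\|_{C^{19/20}(B(x,1))},\qquad N=[A]+\|Y\|_*+[\nabla Y]+[U].$$
In this section constants depend on $\Lambda$ only through the number of unit cubes needed to cover it. The symbol $\mathcal K$ denotes any quantity of the form $e^{C(1+N)}$.

**Lemma 4.** For $m\in\mathcal M_B$ and $p<\infty$, the $L^p(\mathbb P)$ norms of $[A]$, of $\|Y\|_*+[\nabla Y]$ and of $[U]$ are at most $C_p\sqrt B$, $C_pB$ and $C_p(B+B^2)$ respectively. If $m_n\in\mathcal M_B$ converges a.e., the corresponding fields are Cauchy in $L^p(\mathbb P)$ for these seminorms.

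*Proof.* Let $G$ be a stationary field in the first four Wiener chaoses, with spectral density $\sigma$. Hypercontractivity and Sobolev embedding on cubes of side $2^{-j}$ give, for $p>3$,
$$\big(\mathbb E\|G_j\|^p_{L^\infty(\Lambda)}\big)^{1/p}\le C2^{j(3/p-\alpha)}\Big(\int\langle k\rangle^{2\alpha}\sigma(k)\,dk\Big)^{1/2}.$$
The same bound holds for $2^{-j}\nabla G_j$, for $2^j\nabla\Delta^{-1}G_j$ when $j\ge1$, and on a fixed neighbourhood of $\Lambda$. So it suffices to bound the last integral for all $\alpha<1$ when $G=Y$, and for all $\alpha<-1/2$ when $G=A,\nabla Y,U$.

The powers of $B$ follow from homogeneity, so take $B=1$. The density of $A$ is $O(|k|^{-2})$. By (1), that of $Y$ is $O(\langle k\rangle^{-4}|k|^{-1})$. This settles $A$, $Y$ and $\nabla Y$.

The fourth-chaos kernel of $|\nabla Y|^2$ is bounded in Fourier variables by
$$C\langle k_1+k_2\rangle^{-1}\langle k_3+k_4\rangle^{-1}\prod_{i=1}^4|k_i|^{-1}.$$
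Its second-chaos kernel is bounded by
$$\frac C{|k_1||k_2|}\int\frac{dl}{|l|^2\langle k_1+l\rangle\langle k_2-l\rangle}\le C\prod_{i=1}^2|k_i|^{-1}\langle k_i\rangle^{-1/2},$$
where we used Cauchy–Schwarz. Both spectral densities are therefore at most $C|\cdot|^{-5/2}*|\cdot|^{-5/2}=C'|k|^{-2}$. This settles $U$.

Dominated convergence applied to the same kernels gives the Cauchy property. ∎

**Lemma 5.** For band-limited $G$ and $\varphi\in C_c^1(\Lambda)$,
$$\Big|\int FG\varphi\Big|\le C\|F\|_*[G]\,\|\varphi\|_1^{2/5}\big(\|\varphi\|_1+\|\nabla\varphi\|_1\big)^{3/5}.$$
If $G$ and $\varphi$ are vector fields and $\operatorname{div}G=0$, the same bound holds for $\int FG\cdot\varphi$ with $\operatorname{curl}\varphi$ in place of $\nabla\varphi$.

*Proof.* We prove the second statement. The first is the same with divergence in place of curl. Normalise $\|F\|_*=[G]=1$. Trivially,
$$\Big|\int FG_j\cdot\varphi\Big|\le2^{3j/5}\|\varphi\|_1 .$$

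For $j\ge1$ write $G_j=\operatorname{curl}\Psi_j$, with $|\Psi_j|\le C2^{-9j/20}$ on $\Lambda$. Let $F^j$ be a mollification of $F$ at scale $2^{-j}$, so that $|F-F^j|\le C2^{-19j/20}$ and $|\nabla F^j|\le C2^{j/20}$. The identity
$$FG_j=(F-F^j)G_j-\nabla F^j\times\Psi_j+\operatorname{curl}(F^j\Psi_j)$$
gives
$$\Big|\int FG_j\cdot\varphi\Big|\le C2^{-2j/5}\big(\|\varphi\|_1+\|\operatorname{curl}\varphi\|_1\big).$$
Sum the smaller of the two bounds over $j$. ∎

**Proposition 6 (stability).** For every smooth real $h$ and $v\in H_0^1(\Lambda)$,
$$q_{A+h}(e^Yv)\ge\mathcal K^{-1}\|D_hv\|_2^2-\mathcal K\big(1+\|\operatorname{curl}h\|_2^{12/7}\big)\|v\|_2^2 .\tag{6}$$
Consequently, uniformly in $m\in\mathcal M_B$,
$$\mathbb P(\lambda<-x)\le Ce^{-x^{7/6}/C}\qquad(x\ge0).\tag{7}$$

*Proof.* By density take $v\in C_c^\infty(\Lambda)$ with $\|v\|_2=1$, and put $E=1+\|D_hv\|_2^2$. By (4) and the Gagliardo–Nirenberg inequality applied to $|v|$,
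$$\|J_h(v)\|_1\le E^{1/2},\qquad\|\operatorname{curl}J_h(v)\|_1\le E+C\|\operatorname{curl}h\|_2E^{3/4}.$$
Lemma 5 then gives
$$\Big|\int FA\cdot J_h(v)\Big|\le C\|F\|_*[A]\big(E^{4/5}+\|\operatorname{curl}h\|_2^{3/5}E^{13/20}\big).\tag{8}$$
It also gives $|\int FU|v|^2|\le C\|F\|_*[U]E^{3/10}$. Insert both bounds into (5) with $F=e^{2Y}$. Young's inequality yields (6), since $\frac35\cdot\frac{20}7=\frac{12}7$.

By Lemma 4, the set $\{N\le C\}$ has probability at least $1/2$ for some $C$ independent of $m\in\mathcal M_B$. By Borell's inequality, outside an event of probability $e^{-s^2/2}$ we can write $A=A'+h$ with $N(A')\le C$ and $\|h\|_{CM}\le s+1$. Apply (6) to $A'$ and use (2). This gives $\lambda\ge-C(1+s^{12/7})$, which is (7). ∎

## 4. Proof of Theorem 1

We first show that, for any $T$, if $m_n\in\mathcal M_B$ and $m_n\to\beta$ a.e., then $\nu_{m_n}$ converges weakly to a finite nonzero measure $\nu_\beta$.

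**Tightness.** Put $\Xi=e^{CT}\,\mathbb Ee^{-T\lambda(\Lambda_1)}$. For $L\ge1$, formula (3), Davies' bound, IMS localisation and stationarity give
$$\int\chi_L\,e^{\theta\cdot(X_t-X_s)}d\nu_m\le e^{|\theta|^2|t-s|/2}\,\mathbb Ee^{-T\lambda(\Lambda_L)}\le CL^3\,\Xi\,e^{|\theta|^2|t-s|/2}.$$
Therefore
$$\int\chi_L|X_t-X_s|^p\,d\nu_m\le C_pL^3\,\Xi\,|t-s|^{p/2}.\tag{9}$$
By Kolmogorov's criterion, $\int\chi_L(\operatorname{diam}X)^pd\nu_m\le C_pL^3\Xi T^{p/2}$ for $p>3$. Apply this on $\{L/4<\operatorname{diam}X\le L/2\}$ and sum over dyadic multiples of $L$. We obtain
$$\nu_m(\operatorname{diam}X>L)\le C_pL^{3-p}T^{p/2}\,\Xi .\tag{10}$$

By (7), $\Xi$ is bounded on $\mathcal M_B$. So (9), (10) and Kolmogorov's criterion show that the measures $\nu_m$ have bounded mass and are tight in $C^\alpha$ for every $\alpha<1/2$.

**Convergence of the operators.** Fix $\Lambda=\Lambda_L$. For real $s$, let $\mathcal L:H_0^1\to H^{-1}$ be the operator of the form
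$$v\mapsto q_A(e^Yv)+s\|e^Yv\|_2^2 .$$
Consider a set on which $N$ is bounded. By (5) and Lemma 5, $\mathcal L$ is a Lipschitz function of $(A,Y,U)$ there, for the seminorms above. By (6), it is uniformly coercive when $s$ is large. Moreover,
$$(H+s)^{-1}=e^Y\mathcal L^{-1}e^Y .$$
So along any Cauchy sequence of data, the resolvents converge in norm to a positive injective operator.

For $t>0$, $S_t$ is obtained from the resolvent by the function $x\mapsto e^{ts-t/x}$, which is continuous on $[0,\infty)$ and positive on $(0,\infty)$. By Lemma 4, along $m_n$ each $S_t$ therefore converges in probability, in operator norm, to a positive injective operator.

**Identification of the limit.** In (3) take $f_j=e^{i\theta_j\cdot x}$ with $\sum_j\theta_j=0$. The random variable on the left is bounded by $L^3e^{-T\lambda}$, which is uniformly integrable by (7). Hence
$$\int\chi_L\,e^{i\sum_j\theta_j\cdot X_{t_j}}\,d\nu_{m_n}$$
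converges. By (10) we may let $L\to\infty$ uniformly in $n$. Since $X_0=0$, the condition $\sum_j\theta_j=0$ is no restriction, so the finite-dimensional distributions converge.

The limit $\nu_\beta$ is nonzero because $\lim\langle1,S_T1\rangle>0$ a.s. Interlacing two sequences of cutoffs shows that it does not depend on the sequence. Put
$$\mathcal Z(\beta)=\nu_\beta(1),\qquad\mu_\beta=\nu_\beta/\mathcal Z(\beta).$$

**General cross-sections.** The function $m_\varepsilon=\beta|\hat\rho(\varepsilon\,\cdot)|^2$ is bounded and tends to $\beta$, but it is not compactly supported. However, $c_1(m_\varepsilon)<\infty$ and $c_2\le c_1^2$. By dominated convergence, $\nu_{m_\varepsilon1_{\{|k|\le K\}}}\to\nu_{m_\varepsilon}$ in total variation as $K\to\infty$. A diagonal choice of $K$ gives $\nu_{m_\varepsilon}\to\nu_\beta$.

Finally, $c_1(m_\varepsilon)=\beta a_\rho/\varepsilon$ and
$$c_2(m_\varepsilon)=\beta^2\int\frac{|p|^2\,\sigma_\rho(p)}{(\varepsilon^2+|p|^2)^2}\,\bar dp .$$
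Here $\sigma_\rho(p)$ is the integral in (1) with the extra factor $|\hat\rho(k)\hat\rho(p-k)|^2$. It is integrable. Since $\hat\rho$ is bounded and Lipschitz, the extra factor is $1+O(|k|^{1/2}+|p-k|^{1/2})$, so
$$\sigma_\rho(p)=\frac3{16|p|}+O(|p|^{-1/2}).$$
Thus $c_2(m_\varepsilon)=\beta^2\big(\frac3{32\pi^2}\log\frac1\varepsilon+a'_\rho\big)+o(1)$. This proves Theorem 1. ∎

## 5. Proof of Theorem 2

Take $T=1$ and $\Lambda=\Lambda_L$, and put $\lambda_-=\max(0,-\lambda)$. Stochastic integrals are not continuous functions of the path, so we need to approximate them uniformly in the cutoff.

**Lemma 7.** For $s,t\in(0,1]$, Lipschitz $f$ and each coordinate $x_a$,
$$\|[S_t,f]\|\le C\sqrt t\,\|\nabla f\|_\infty e^{t\lambda_-},\qquad \|[S_t,x_a]S_s\|\le\mathcal K\,t^{7/10}s^{-1/2}e^{(t+s)\lambda_-}.$$

*Proof.* For the first bound we may take $f$ real. It then follows from Davies' bound and Cauchy's estimate for $z\mapsto e^{-zf}S_te^{zf}$.

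For the second, put $\tilde H=H+\lambda_-+1$. By (6), $\|v\|_{H^1}\le\mathcal K\|\tilde H^{1/2}e^Yv\|_2$. For $u=e^Yv$ and $u'=e^Yv'$,
$$\langle u',(\partial_a+iA_a)u\rangle=\int e^{2Y}\bar v'\big(\partial_av+(\partial_aY+iA_a)v\big).$$
By Lemma 5 with $\varphi=\bar v'v$, the modulus of this expression is at most
$$\mathcal K\|u'\|_2^{2/5}\,\|\tilde H^{1/2}u'\|_2^{3/5}\,\|\tilde H^{1/2}u\|_2 .$$
Insert this into Duhamel's formula
$$[S_t,x_a]=\int_0^tS_r(\partial_a+iA_a)S_{t-r}\,dr$$
and use $\|\tilde H^{1/2}S_r\|\le Cr^{-1/2}e^{r\lambda_-}$ for $r\le2$. The result follows on integrating $r^{-3/10}$. ∎

**The current.** Let $\hat\xi_n$ be the Riemann sum on the points $t_i=i2^{-n}$, and put $\delta=2^{-n-1}$. The $a$-th component of $\hat\xi_{n+1}(k)-\hat\xi_n(k)$ is $\sum_i\eta_i$, where
$$\eta_i=\big(e^{ik\cdot X_{t_i+\delta}}-e^{ik\cdot X_{t_i}}\big)\big(X^a_{t_{i+1}}-X^a_{t_i+\delta}\big).$$
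Expand $\int\chi_L|\sum_i\eta_i|^2d\nu_m$. By (9), the diagonal terms and the terms involving the last interval contribute $O(\delta)$ in total.

Each product $\eta_i\bar\eta_j$ is translation invariant. For $i<j$, formula (3) expresses its integral as
$$L^{-3}\,\mathbb E\big\langle1,S_{t_i}[S_\delta,e^{ik\cdot x}][S_\delta,x_a]S_{t_j-t_{i+1}}[S_\delta,e^{-ik\cdot x}][S_\delta,x_a]S_{1-t_{j+1}}1\big\rangle .$$
Apply the first bound of Lemma 7 to the first three commutators, and either bound to the last one. The remaining terms then sum to at most
$$C\,\mathbb E\big[e^{\lambda_-}\min(1,\mathcal K\delta^{1/5})\big].$$
Both $e^{\lambda_-}$ and $\log\mathcal K$ have all moments bounded uniformly on $\mathcal M_B$. Splitting according to whether $\mathcal K\le\delta^{-1/10}$, we get
$$\sup_{m\in\mathcal M_B}\int\chi_L\,\|\hat\xi_{n+1}-\hat\xi_n\|^2_{L^2(|k|\le K)}\,d\nu_m\le C_{B,K,L}\,n^{-4}.\tag{11}$$

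The integrand is continuous and nonnegative, so (11) also holds for $\nu_\beta$. This gives the almost sure convergence. Together with (10), it also shows that $\hat\xi_n\to\hat\xi$ in $\nu_m$-measure uniformly in $m\in\mathcal M_B$. Hence the distribution of $\mathcal H^K$ under $\nu_m$ converges to its distribution under $\nu_\beta$ as $m\to\beta$.

**The energy.** Write $\varkappa=3/(32\pi^2)$ and $1_K=1_{\{|k|\le K\}}$. Let $c_2(\cdot,\cdot)$ be the bilinear form associated with $c_2$. Uniformly in $K'\ge K\ge2$,
$$c_2(1_K,1_{K'})=\varkappa\log K+O(1).$$
Indeed, by (1) this is the value of the integral over $\{|k+l|\le K\}$. Where the two domains of integration differ, one of $k,l,k+l$ has length at most $K$ and another has length greater than $K$. The integral of $|k|^{-2}|l|^{-2}|k+l|^{-2}$ over that set is finite, and by scaling it does not depend on $K$.

Take $m=\beta1_{K'}$ and $m_t=m+t1_K$, with $t\ge-\beta$ fixed. Since $c_1(1_K)=K/(2\pi^2)$,
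$$\int e^{-t(\mathcal H^K-K/2\pi^2)}d\nu_m=e^{c_2(m_t)-c_2(m)}\nu_{m_t}(1)\le CK^{\varkappa(2\beta t+t^2)}.$$
Let $K'\to\infty$, and put $R_K=\mathcal H^K-K/(2\pi^2)+2\varkappa\beta\log K$. Then
$$\int e^{-tR_K}d\mu_\beta\le CK^{\varkappa t^2}.$$

For $\beta>0$, use small $t$ of both signs. Markov's inequality and Borel–Cantelli give $R_K/\log K\to0$ along dyadic $K$. For $\beta=0$, small positive $t$ gives $\liminf R_K/\log K\ge0$.

The energy $\mathcal H^K$ is the same Borel function of the path for every $\beta$. Hence the measures $\mu_\beta$ are carried by disjoint sets. ∎

## 6. Proof of Theorem 3

### 6.1 Rescaling and a priori bounds

Put
$$g=\beta^{-2},\qquad\tau=g^{-3}=\beta^6 .$$
The rescaled path $\beta^3X_{t/\tau}$ has time horizon $\tau$ and inverse temperature $g$. The rescaling preserves $\mathcal H_m$ and $Tc_1$. In $Tc_2$ it replaces $\langle p\rangle^2$ by $\beta^6+|p|^2$. By (1), this changes the logarithm of the total mass by $O(\beta^2\log\beta)=o(\tau)$.

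So take $T=\tau$ and
$$m=m^\delta=g\,1_{\{\delta/g\le|k|\le K\}},\qquad0\le\delta\le1,\quad K\ge g^{-2}.$$
We need estimates for $\delta=0$ as $g\to0$, uniformly in $K$. Both $\mathcal H_m$ and $c_2(m)$ increase with $m$, and $c_1(m^0)-c_1(m^\delta)\le\delta$. Hence
$$\nu_{m^0}\le e^{\delta\tau}\nu_{m^\delta},\tag{12}$$
so for upper bounds we may take $\delta>0$.

Below, $\Lambda$ is a union of at most $n$ cubes of side $R$. Functions $u,v$ may take values in $\mathbb C^n$, with $q_A$ and $J_h$ summed over components; Section 3 is unchanged. Constants may depend on $\delta,n,R$, but not on $g$, $K$ or the positions of the cubes. Norms $\|\cdot\|_p$ are taken on $\Lambda$, and $g$ is small.

Call a field $A'$ *regular* if it and its associated fields $Y',U'$ satisfy
$$[A']\le C_0\sqrt g,\qquad\|Y'\|_*+[\nabla Y']+[U']\le C_0g .$$
By Lemma 4 we can fix $C_0$ so that this has probability at least $9/10$.

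Let $\|v\|_2\le2$ and $E=1+\|D_hv\|_2^2$. For regular $A'$, use (5), apply (8) with $F=e^{2Y'}-1$, and bound the $U'$ term as in Proposition 6. This gives
$$\Big|q_{A'+h}(e^{Y'}v)-\tfrac12\|D_hv\|_2^2-\int A'\cdot J_h(v)\Big|\le Cg^{9/10}\Big(E+(g\|\operatorname{curl}h\|_2)^{12/7}\Big).\tag{13}$$
Gagliardo–Nirenberg gives $\|v\|_{20/9}\le CE^{3/40}$ and $\|v\|_{40/9}^2\le CE^{33/40}$. By (4) and Hölder's inequality, for smooth vector fields $w$ and $\Psi$,
$$\begin{aligned}\Big|\int w\cdot J_h(v)\Big|&\le C\|w\|_{20}E^{23/40},\\ \Big|\int\operatorname{curl}\Psi\cdot J_h(v)\Big|&\le\|\Psi\|_\infty E+C\|\Psi\|_{20}\|\operatorname{curl}h\|_2E^{33/40}.\end{aligned}\tag{14}$$

**Lemma 8.** For each $r\ge1$, outside an event of probability $e^{-\tau r^2/2}$ there is a regular $A'$ such that
$$q_A(e^{Y'}v)\ge\tfrac14\|\nabla|v|\|_2^2-Cr^{30/17}\qquad\text{whenever }\|v\|_2\le2 .$$
In particular, $\mathbb Ee^{-2\tau\lambda}\le e^{C\tau}$.

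*Proof.* Split a sample $A'$ of $\gamma$ as $w+\operatorname{curl}\Psi$, where $w$ is the sum of the Littlewood–Paley blocks with $2^j\le r^{3/2}/g$. The pointwise variances of $w$ and $\Psi$ are $O(r^{3/2})$ and $O(g^2r^{-3/2})$. So with probability at least $1/2$, $A'$ is regular and
$$\|w\|_{20}\le Cr^{3/4},\qquad\|\Psi\|_{20}\le Cgr^{-3/4},\qquad\|\Psi\|_\infty\le C[A']\le C\sqrt g .$$

By Borell's inequality and (2), outside an event of the stated probability we have $A=A'+h$ with such an $A'$ and $g\|\operatorname{curl}h\|_2\le2r$. Then (13) and (14) give
$$q_A(e^{Y'}v)\ge\tfrac13E-C\big(r^{3/4}E^{23/40}+r^{1/4}E^{33/40}+r^{12/7}\big).$$
Young's inequality proves the first claim. The second follows by summing over integers $r$, because $30/17<2$. ∎

### 6.2 A Gaussian comparison measure

Let $\phi\in H_0^1(\Lambda)$ satisfy $0\le\phi\le\Phi$ and $\|\phi\|_{H^1}\le C_1$. Define
$$F_\phi(A)=\frac12\int\phi^2\big(|A|^2-2c_1\big),\qquad Z_\phi=\mathbb Ee^{-\tau F_\phi},\qquad\gamma_\phi=Z_\phi^{-1}e^{-\tau F_\phi}\gamma .$$
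The measure $\gamma_\phi$ is Gaussian. Its Cameron–Martin norm is given by
$$\|h\|_\phi^2=\|h\|_{CM}^2+\tau\|\phi h\|_2^2\ \ge\ \tau\big(g^2\|\operatorname{curl}h\|_2^2+\|\phi h\|_2^2\big).\tag{15}$$

**Lemma 9.** The following hold uniformly in such $\phi$.

(a) $\tau^{-1}\log Z_\phi\le\frac1{6\pi}\int\phi^3+o(1)$, with equality if $\delta=0$.

(b) There is a coupling of $A'\sim\gamma$ and $z=A'+b\sim\gamma_\phi$ such that, with probability at least $1/2$, the following properties hold:

- $A'$ is regular, $|F_\phi(A')|\le Cg$ and $\|b\|_\phi\le C\sqrt\tau$;
- if $\delta>0$, then $\|b\|_{20}\le C\sqrt\Phi$, and $z=\operatorname{curl}\Psi$ with $\|\Psi\|_\infty\le C\sqrt g$ and $\|\Psi\|_{20}\le Cg$.

Here $C$ does not depend on $\Phi$, provided $g$ is small depending on $\Phi$.

*Proof.* (a) Put $M=\tau(\phi\Sigma)^*\phi\Sigma$, a positive trace class operator, and $\Theta(x)=x-\log(1+x)$. Gaussian integration gives
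$$\log Z_\phi=\tfrac12\operatorname{tr}\Theta(M).$$
The nonzero eigenvalues of $M$ are those of $\phi\,\omega(-ig\nabla)\,\phi$, where
$$\omega(p)=|p|^{-2}\,\Pi_p\,1_{\{\delta\le|p|\le gK\}} .$$

First restrict $\omega$ to $1/j\le|p|\le j$ with $j$ fixed, and write $\omega$ also for the operator. Then $\|\phi\omega\|_{HS}^2=O(\tau)$. By continuity of translations in $L^2$ and the $H^1$ bound on $\phi$,
$$\|[\omega,\phi]\|_{HS}^2=\tau\iint|\hat\phi(l)|^2\,|\omega(p+gl)-\omega(p)|^2\,\bar dp\,\bar dl=o(\tau).$$
Commuting the factors gives, for each integer $s\ge1$,
$$\operatorname{tr}(\phi\omega\phi)^s=\operatorname{tr}(\phi^s\omega^s\phi^s)+o(\tau)=\tau\iint\operatorname{tr}\big(\phi(x)^2\omega(p)\big)^s\,dx\,\bar dp+o(\tau).$$
Polynomial approximation of $\Theta(x)/x$ extends this formula to $\Theta$.

Now remove the restriction. The omitted low frequencies contribute an operator of trace norm $O(\tau/j)$. The omitted high frequencies contribute one of squared Hilbert–Schmidt norm $O(\Phi^2\tau/j)$. Both $\Theta$ and $\sqrt\Theta$ are Lipschitz on $[0,\infty)$. So the Lidskii and Hoffman–Wielandt eigenvalue inequalities allow $j\to\infty$. Since $\Pi_p$ has rank two,
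$$\tau^{-1}\log Z_\phi=\int dx\int_{|p|\ge\delta}\Theta\big(\phi(x)^2/|p|^2\big)\,\bar dp+o(1).$$
Finally, $\int\Theta(s/|p|^2)\,\bar dp=s^{3/2}/(6\pi)$, because its derivative in $s$ is
$$\int\Big(\frac1{|p|^2}-\frac1{|p|^2+s}\Big)\bar dp=\frac{\sqrt s}{4\pi}.\tag{16}$$

(b) Let $\Gamma=(1+M)^{-1/2}$, $A'=\Sigma\zeta$ and $b=-\Sigma(1-\Gamma)\zeta$. Then $z=A'+b$ has law $\gamma_\phi$. By (a),
$$\mathbb E\|b\|_\phi^2\le\operatorname{tr}\big((1+M)(1-\Gamma)^2\big)\le C\operatorname{tr}\Theta(M)\le C\tau .$$
By (1),
$$\mathbb EF_\phi(A')^2\le Cg^2\int|\widehat{\phi^2}(p)|^2|p|^{-1}dp\le Cg^2 .$$

Suppose $\delta>0$, and put $\bar M=\tau\Phi^2\Sigma^2\ge M$. Operator monotonicity gives
$$(1-\Gamma)^2\le\frac M{1+M}\le\frac{\bar M}{1+\bar M}.$$
With (16), this yields $\mathbb E|b(x)|^2\le\Phi/(2\pi)$.

The field $\operatorname{curl}(-\Delta)^{-1}A'$ has pointwise variance $O(g^2/\delta)$, and its expected supremum on $\Lambda$ is $O(\sqrt g)$. The covariance of $z$ is dominated by that of $A'$. By Anderson's inequality, the same bounds hold for $\Psi=\operatorname{curl}(-\Delta)^{-1}z$. Markov's inequality completes the proof. ∎

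Let $\mathcal G_\phi$ be the set of fields $z$ that have a decomposition with the properties in (b). Then $\gamma_\phi(\mathcal G_\phi)\ge1/2$.

### 6.3 Lower bound on the partition function

Take $\delta=0$, a cube $\Lambda$, and $0\le\phi\in C_c^\infty(\Lambda)$ with $\|\phi\|_2=1$. By (3) and Cauchy–Schwarz in $x$,
$$\nu_m(1)\ge\mathbb E\langle\phi,S_\tau\phi\rangle=Z_\phi\int e^{\tau F_\phi}\langle\phi,S_\tau\phi\rangle\,d\gamma_\phi .$$
The integrand is nonnegative.

We have $Z_\phi\ge1$, and $Z_{\sqrt2\phi}\le e^{C\tau}$ by Lemma 9(a). Hence $\int e^{\pm\tau F_\phi}d\gamma_\phi\le e^{C\tau}$. So with $\gamma_\phi$-probability at least $1/3$, we have $z\in\mathcal G_\phi$ and $|F_\phi(z)|\le C+1$.

For such $z$, let $u=e^{Y'}\phi/\|e^{Y'}\phi\|_2$, so that $\|u-\phi\|_2=O(g)$. Since $J_b(\phi)=b\phi^2$, (13) gives
$$E_0:=q_z(u)=\tfrac12\|\nabla\phi\|_2^2+F_\phi(z)+o(1).$$
By (6), $\lambda\ge-Cg^{-12/7}$.

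Fix $\eta>0$. The spectral measure of $u$ has mean $E_0$ and support in $[\lambda,\infty)$. It therefore gives $(-\infty,E_0+\eta]$ mass at least
$$\frac\eta{E_0+\eta-\lambda}\ge c_\eta\,g^{12/7}.$$
Since $g=o(g^{6/7})$, the same holds for the spectral measure of $\phi$, with a smaller constant. Thus
$$\langle\phi,S_\tau\phi\rangle\ge c_\eta\,g^{12/7}e^{-\tau(E_0+\eta)}.$$
With Lemma 9(a), this gives $\tau^{-1}\log\nu_m(1)\ge\mathcal F(\phi)-\eta-o(1)$. Optimising over $\phi$ and $\eta$,
$$\nu_{m^0}(1)\ge e^{\tau(\mathfrak c-o(1))}.\tag{17}$$

### 6.4 Upper bound with a constraint

Let $W:\mathbb R^3\to\mathbb R^l$ be bounded and continuous, and let $y\in\mathbb R^l$. Put
$$G(\psi)=\Big|\int W\psi^2-y\Big|^2,\qquad \mathfrak c_G=\max\Big(0,\ \sup_{\|\psi\|_2=1}\big(\mathcal F(\psi)-G(\psi)\big)\Big),$$
$$\lambda_G(\Lambda)=\inf\big\{q_A(u)+G(|u|):\ u\in H_0^1(\Lambda;\mathbb C^n),\ \|u\|_2=1\big\}.$$

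**Proposition 10.** For $\delta>0$, $\ \mathbb Ee^{-\tau\lambda_G(\Lambda)}\le e^{\tau(\mathfrak c_G+o(1))}$.

*Proof.* **Step 1: a finite set of profiles.** We have $\lambda_G\ge\lambda$. By Lemma 8 and Cauchy–Schwarz, we can fix $r$ so that any event of probability at most $e^{-\tau r^2/2}$ contributes at most $1$ to the expectation. We may discard a bounded number of such events. The event $\{\lambda_G\ge0\}$ also contributes at most $1$, so only functions $u$ with $q_A(u)\le0$ matter.

Discard the exceptional event of Lemma 8. Then for each such $u$, the modulus $|u|$ agrees, up to a pointwise factor $1+O(g)$, with an element of
$$\mathcal B=\{f\in H_0^1(\Lambda):\ f\ge0,\ \|f\|_{H^1}\le C_1\}.$$

Fix a large $\Phi$. From now on $C$ is independent of $\Phi$, while $C_\Phi$ and the terms $o(1)$ may depend on it. By Rellich's theorem, $\{f\wedge\Phi:f\in\mathcal B\}$ contains a finite $\Phi^{-2}$-net $\mathcal N$ for the $L^5$ norm. Its size is bounded independently of the positions of the cubes. Since $\mathcal B$ is bounded in $L^6$, for each $f\in\mathcal B$ there is $\phi\in\mathcal N$ with
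$$\|f-\phi\|_5\le C\Phi^{-1/5},\qquad\|f^2-\phi^2\|_{3/2}\le C\Phi^{-2}.\tag{18}$$
For small $g$ these bounds persist when $f$ is multiplied by $1+O(g)$.

**Step 2: decomposition of the field.** For $\phi\in\mathcal N$, let $d_\phi(A)$ be the $\|\cdot\|_\phi$-distance from $A$ to $\mathcal G_\phi$. The fields $A'$ in Lemma 9(b) form a set of $\gamma$-measure at least $1/2$, and each lies within distance $C\sqrt\tau$ of $\mathcal G_\phi$. Also
$$\|h\|_\phi^2\le(1+\Phi^2/\delta^2)\|h\|_{CM}^2 .$$
By Borell's inequality for $\gamma$, we may therefore discard the events $\{d_\phi>C_\Phi\sqrt\tau\}$, $\phi\in\mathcal N$.

Now take a unit vector $u$ with $q_A(u)\le0$, and let $\phi$ be its profile from Step 1. Write
$$A=z+h,\qquad z=A'+b\in\mathcal G_\phi,\qquad\|h\|_\phi^2\le d_\phi^2+1 .$$
Put $\tilde h=b+h$, $u=e^{Y'}v$ and $f=|v|$. Then (18) holds for $f$.

By (15), $g\|\operatorname{curl}\tilde h\|_2\le C_\Phi$. Since the multiplier $\Sigma$ is bounded by $g^{3/2}/\delta$, also $\|\tilde h\|_2\le C_\Phi$. With $E=1+\|D_{\tilde h}v\|_2^2$, apply (13) and (14) to $A'=\operatorname{curl}\Psi-b$. This gives
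$$0\ge q_A(u)\ge\tfrac14E-C_\Phi E^{33/40},$$
so $E\le C_\Phi$.

**Step 3: comparison with $F_\phi$.** By (13) and the three relations in (4),
$$\begin{aligned}q_A(u)&=\tfrac12\|D_hv\|_2^2+\int z\cdot J_{\tilde h}(v)-\tfrac12\int|b|^2f^2+o(1)\\&\ge\tfrac12\|\nabla f\|_2^2+\int\big(\Psi\cdot\operatorname{curl}\tilde h-\tfrac12|b|^2\big)f^2-o(1).\end{aligned}$$
By (18) and Lemma 9(b), replacing $f^2$ by $\phi^2$ in the last integral costs at most
$$\|\Psi\|_{20}\|\operatorname{curl}\tilde h\|_2\|f^2-\phi^2\|_{20/9}+\|b\|_6^2\|f^2-\phi^2\|_{3/2}\le C\Phi^{-1/5}\big(1+g\|\operatorname{curl}h\|_2\big).$$
The right side is at most $C\Phi^{-1/5}+\frac12g^2\|\operatorname{curl}h\|_2^2$, with a new $C$.

Integration by parts gives
$$\int\phi^2\,\Psi\cdot\operatorname{curl}\tilde h=\int\phi^2z\cdot\tilde h+o(1),$$
because the error is at most $\|\Psi\|_\infty\|\nabla\phi^2\|_2\|\tilde h\|_2\le C_\Phi\sqrt g$. Expanding squares gives the exact identity
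$$\int\phi^2\big(z\cdot\tilde h-\tfrac12|b|^2\big)=F_\phi(A)-F_\phi(A')-\tfrac12\|\phi h\|_2^2 .$$
Combining these with (15),
$$q_A(u)\ge\tfrac12\|\nabla f\|_2^2+F_\phi(A)-\frac{d_\phi^2}{2\tau}-C\Phi^{-1/5}-o(1).\tag{19}$$

Since $\|f\|_2=1+O(g)$, the definition of $\mathfrak c_G$, (18) and Lemma 9(a) give
$$\tfrac12\|\nabla f\|_2^2+G(|u|)\ge\tau^{-1}\log Z_\phi-\mathfrak c_G-C\Phi^{-1/5}-o(1).\tag{20}$$

**Step 4: integration.** By (19) and (20), the remaining part of $\mathbb Ee^{-\tau\lambda_G}$ is at most
$$e^{\tau(\mathfrak c_G+C\Phi^{-1/5}+o(1))}\sum_{\phi\in\mathcal N}\int e^{d_\phi^2/2}\,1_{\{d_\phi\le C_\Phi\sqrt\tau\}}\,d\gamma_\phi .$$
By Borell's inequality for $\gamma_\phi$, each integral is at most $1+C_\Phi^2\tau/2$. Let $g\to0$ and then $\Phi\to\infty$. ∎

### 6.5 Return to paths

Put $\ell(X)=\tau^{-1}\int_0^\tau W(X_t)\,dt$. Take $\delta>0$, $L=e^{\delta\tau}$, $R=1/\delta$ and $n=l+2$. We claim that
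$$\int d\nu_m\,L^{-3}\!\int dx\,1_{\{x+X\subset\Lambda_L\}}\,e^{-\tau|\ell(x+X)-y|^2}\le e^{\tau(\mathfrak c_G+C_l\delta+o(1))},\tag{21}$$
where $C_l$ depends only on $l$.

The left side equals $\mathbb EI(A)$, where $I(A)$ is obtained by replacing $e^{-\mathcal H_m}$ with $e^{i\int A(x+X)\cdot dX}$. Fix $A$. For any $s\in\mathbb R^l$,
$$e^{-\tau|\ell-y|^2}=e^{-\tau(2s\cdot(\ell-y)-|s|^2)}\,e^{-\tau|\ell-y-s|^2}.$$
The last factor is a Gaussian average of phases $e^{i\theta\cdot(\ell-y-s)}$. In the Feynman–Kac–Itô formula, each phase adds a purely imaginary potential, which leaves the real part of the form unchanged. With IMS localisation we get
$$|I(A)|\le\exp\Big(C\delta^2\tau-\tau\inf_{(t,w)\in\mathcal C}\big[t+2s\cdot(w-y)-|s|^2\big]\Big).$$
Here $\mathcal C$ is the convex hull of the points $(q_A(u),\int W|u|^2)\in\mathbb R^{1+l}$, where $u$ ranges over scalar unit vectors supported in one of the $O(L^3)$ localisation cubes.

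This bound holds for every $s$, so we may optimise $s$ for the given $A$. The variable $w$ is bounded, so we can restrict $s$ to a compact ball containing all values of $w-y$. The minimax theorem then turns the supremum over $s$ of the infimum into
$$\inf_{(t,w)\in\mathcal C}\big(t+|w-y|^2\big).$$
By Carathéodory's theorem, a point of $\mathcal C$ is a convex combination of $n$ generating points, with functions $u_i$ and weights $\alpha_i$. Taking $u=(\sqrt{\alpha_i}\,u_i)_{i\le n}$ shows that this infimum is at least $\min_\Lambda\lambda_G(\Lambda)$, where $\Lambda$ ranges over the $O(L^{3n})$ unions of $n$ cubes. Proposition 10 now gives (21).

**Free energy.** By (10) and Lemma 8, with $p$ large depending on $\delta$, we have $\nu_m(\operatorname{diam}X>L/2)\le1$ for small $g$. Use (21) with $W=0$ and $y=0$, then use (12), and let $\delta\to0$. This gives
$$\nu_{m^0}(1)\le e^{\tau(\mathfrak c+o(1))}.$$
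This bound and (17) are uniform in $K$. Letting $K\to\infty$ proves the first assertion of Theorem 3.

**Profile.** Let $W(x)=(\cos p_j\cdot x,\ \sin p_j\cdot x)_j$ for finitely many $p_j$, and let
$$\mathcal O=\Big\{\int W\,\psi_*^2(\cdot-x):\ x\in\mathbb R^3\Big\}.$$
Translations act on $\ell$ by rotations that preserve $\mathcal O$. So for $\eta>0$, the event $\mathcal A=\{\operatorname{dist}(\ell(X),\mathcal O)>\eta\}$ is open and translation invariant.

By the compactness of maximising sequences, there is $\theta>0$ such that $\mathfrak c_G\le\mathfrak c-3\theta$ whenever $\operatorname{dist}(y,\mathcal O)\ge\eta$. Cover the possible values of $\ell$ on $\mathcal A$ by finitely many balls of radius $\sqrt\theta$ centred at such points $y$. Then, for every $x$,
$$1_{\mathcal A}(X)\le e^{\tau\theta}\sum_ye^{-\tau|\ell(x+X)-y|^2}.$$
Apply (21), the diameter bound and (12), with $\delta$ small. For small $g$ this gives
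$$\nu_{m^0}(\mathcal A)\le e^{\tau(\mathfrak c-\theta)}.$$
Since $\mathcal A$ is open, the bound survives the weak limit $K\to\infty$. By (17), the probability of $\mathcal A$ tends to zero.

Let $\varrho$ be the occupation measure in Theorem 3. If $p_0+\dots+p_s=0$, the product $\prod_{j=0}^s\hat\varrho(p_j)$ is translation invariant. By what we have just proved, it converges in probability to $\prod_{j=0}^s\widehat{\psi_*^2}(p_j)$.

Recentre $\varrho$ at a point sampled from $\varrho$. The expectations of these products are the characteristic functions of the moment measures of the recentred random measure. By Lévy's theorem all its moment measures converge. Hence it converges in law to $\psi_*^2\,dx$ recentred in the same way, which is a random translate of $\psi_*^2\,dx$.

The distance to the set of translates is continuous and translation invariant, and it vanishes on this limit. It therefore tends to zero in probability. ∎
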